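\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title[Cluster sizes in near-critical long-range percolation]{The cluster-size distribution of near-critical long-range percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cluster of the origin in long-range percolation on $\Z^d$ with kernel $\|x\|^{-d-\alpha}$, where $0<\alpha<1$ and $d\neq3\alpha$. We obtain upper and lower bounds of the same form for the probability that this cluster has exactly $n$ vertices, uniformly in $n$ and on both sides of the critical point. For $d<3\alpha$ they establish the Fisher--Stauffer scaling form, up to constants in the prefactor and in the exponent. For $d>3\alpha$ they show that the law of a slightly supercritical finite cluster has three regimes: polynomial, exponential and stretched exponential.
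\end{abstract}

\maketitle

\section{Introduction}

Consider long-range percolation on $\Z^d$ with kernel $J(x)=\|x\|^{-d-\alpha}$, where $\|\cdot\|$ is a norm and $0<\alpha<1$. Distinct vertices $x,y$ are joined with probability $1-e^{-\beta J(x-y)}$, independently for different pairs. Let $\beta_c\in(0,\infty)$ be the critical point and $K$ the cluster of the origin, and put
\[
p(n)=\P[|K|=n],\qquad \chi=\E|K|,\qquad \theta=\P[|K|=\infty].
\]
The classical scaling hypothesis of Fisher \cite{F67} and Stauffer \cite{S79} asserts that near $\beta_c$,
\begin{equation}\label{FS}
p(n)\approx n^{-1-1/\delta}f_\pm(n/\zeta).
\end{equation}
Here $\delta$ is a critical exponent, $\zeta=\zeta(\beta)$ is a characteristic volume, and $f_-$ and $f_+$ are rapidly decreasing functions, one for each side of $\beta_c$. The scaling relations between the volume exponents are usually derived from (\ref{FS}), see Chapter 9 in \cite{G99}.

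For nearest-neighbour percolation several parts of this picture are classical. Kesten \cite{K87} proved the resulting relations between moments in the plane. Hara and Slade \cite{HS00} found the asymptotics of $p(n)$ at the critical point in sufficiently high dimension. For a fixed non-critical parameter, the order of $\log p(n)$ was found in \cite{ADS80,AN84,KZ90}. Estimates that are uniform in the parameter are harder, especially on the supercritical side. For the tail of $|K|$, they were obtained on the subcritical side in high dimension \cite{HMS23}, and on both sides for a class of nonamenable graphs by Hutchcroft \cite{H22}, who left the Euclidean case as an open problem.

For the long-range model, Hutchcroft \cite{H25a,H25b,H25c} recently determined the tail of $|K|$ at $\beta_c$, and found that
\[
\delta=\max\Big\{2,\frac{d+\alpha}{d-\alpha}\Big\}.
\]
He also estimated the slightly subcritical moments in \cite{H25b}. Jorritsma, Komj\'athy and Mitsche \cite{JKM24} showed that for fixed $\beta>\beta_c$, finite clusters have a stretched exponential tail with exponent $1-\alpha/d$. Their constants depend on $\beta$. These results leave open how the critical power law turns into the supercritical decay, and they do not give (\ref{FS}). Our purpose is to answer both questions. Define
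\[
\zeta=\begin{cases}\chi^{\delta/(\delta-1)},&\beta<\beta_c,\\ \infty,&\beta=\beta_c,\\ \theta^{-\delta},&\beta>\beta_c,\end{cases}
\qquad
\Phi(n)=\begin{cases}n/\zeta,&\beta\le\beta_c,\\ \min\{n/\zeta,\ \theta^{1+\alpha/d}n^{1-\alpha/d}\},&\beta>\beta_c.\end{cases}
\]
Our main result, Theorem \ref{main}, states that if $d\ne3\alpha$, then for all $n\geq1$ and all $\beta$ in a neighbourhood of $\beta_c$,
\begin{equation}\label{law}
c\,n^{-1-1/\delta}e^{-C\Phi(n)}\le p(n)\le C\,n^{-1-1/\delta}e^{-c\Phi(n)},
\end{equation}
where $c,C>0$ depend on neither $n$ nor $\beta$. If $d<3\alpha$, the second term in the minimum equals $(n/\zeta)^{1-\alpha/d}$, so (\ref{law}) has the form (\ref{FS}). If $d>3\alpha$ and $\beta=\beta_c+\varepsilon$, there are two characteristic volumes. The decay is polynomial up to $n=\varepsilon^{-2}$, exponential up to $n=\varepsilon^{1-d/\alpha}$, and stretched exponential beyond.

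In Section \ref{s:tail} we prove the tail version of (\ref{law}), which is Theorem \ref{tail}. The main step is Lemma \ref{key}. It shows that a giant cluster appears at the first scale where the tail exceeds a large multiple of the critical tail. Proposition \ref{giant} then gives a large deviation bound for this cluster, uniformly in $\beta$. Throughout, we delete a family of long edges and put it back as a Poisson process independent of the truncated clusters. For the large jumps of a branching process this device is used by He and Li \cite[Theorem 3.1]{HL14}.

In Section \ref{s:local} we pass from tails to point probabilities. The deleted edges attach other clusters to a truncated cluster by independent coin tosses. Attaching small clusters makes the law of $|K|$ smooth, in the spirit of the multi-scale smoothing of \cite{BFR17}. For the lower bound we attach rare large clusters by very long edges, with sizes that decrease geometrically, until the total is exactly $n$.

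We do not prove that the functions $f_\pm$ exist as limits. We also do not treat $\alpha\geq1$, or the two cases $(d,\alpha)=(1,1/3)$ and $(2,2/3)$, where logarithmic corrections occur \cite{H25c}.

Section \ref{s:pre} collects the known results that we use and some general lemmas. Sections \ref{s:tail} and \ref{s:local} treat the tail estimates and the local estimates, respectively.

\section{Preliminaries}\label{s:pre}

\subsection{Long-range percolation}

Throughout, $0<\alpha<1$, $d\neq3\alpha$ and $\beta_c/2\le\beta\le2\beta_c$. The letters $c,C$ denote positive constants that depend only on $d$, $\alpha$, the norm, and constants fixed earlier. The symbol $\asymp$ means equality up to such constants. Put $b=1/\delta$ and $f=(d+\alpha)/2$, and note that
\begin{equation}\label{dim}
R^\alpha\asymp t^{1-b}\quad\text{implies}\quad
\begin{cases}R^f\asymp t&\text{if }d<3\alpha,\\ R^f/t\to\infty\text{ as }t\to\infty&\text{if }d>3\alpha.\end{cases}
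\end{equation}
For $\beta\neq\beta_c$ we have
\begin{equation}\label{Phi}
\Phi(\zeta)=1,\qquad \lambda^{1-\alpha/d}\Phi(t)\le\Phi(\lambda t)\le\lambda\Phi(t)\quad(\lambda\geq1).
\end{equation}
In particular, a factor $e^{-c\Phi(t)}$ absorbs any fixed power of $1\vee(t/\zeta)$.

Let $K_x$ be the cluster of $x$, and set
\[
F(t)=\P[|K|\geq t],\qquad G(t)=\P[t\le|K|<\infty],\qquad \mu(t)=\E[|K|\wedge t]=\int_0^tF(s)\,ds.
\]
A subscript $c$ refers to $\beta=\beta_c$. Let $B_R=\{1,\dots,R\}^d$, and let $Z_R$ be the size of the largest cluster of the graph induced on $B_R$.

By \cite{H25a}, \cite[Theorem II.1.1]{H25b} and \cite[Theorem 1.4]{H24},
\begin{equation}\label{crit}
F_c(t)\asymp t^{-b}\quad(t\geq1),\qquad \P_c[0\leftrightarrow x]\le C\|x\|^{\alpha-d}\quad(x\neq0).
\end{equation}
For $d>3\alpha$ the second bound gives the triangle condition. Hence, by \cite{AN84,BA91},
\begin{equation}\label{mf}
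\zeta\asymp|\beta-\beta_c|^{-2}\qquad\text{if }d>3\alpha.
\end{equation}
For any summable translation invariant kernel, $1/\chi$ is continuous in $\beta$ and is positive exactly when $\beta<\beta_c$, and
\begin{equation}\label{tree}
\E|K|^j\le(2j-3)!!\,\chi^{2j-1},\qquad j\geq1,
\end{equation}
see \cite{AB87,AN84}. Also $F(t)$ is continuous in $\beta$ for fixed $t$. It follows that $\zeta\to\infty$ as $\beta\to\beta_c$.

\subsection{Vertices in large clusters}

In this subsection we consider independent bond percolation on any countable set, and all constants are universal. For a finite nonempty set $S$, put
\[
V_k(S)=\#\{x\in S:|K_x|\geq k\},\qquad \Sigma(S)=\sum_{x,y\in S}\P[x\leftrightarrow y].
\]
Let $w_x=|K_x\cap S|$ and $Z=\max_xw_x$, and let $m_S$ be the least integer $m$ with $\P[Z\geq m]\le1/e$. The universal tightness theorem \cite[Theorem 2.2]{H21} states that for $\lambda\geq1$,
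\begin{equation}\label{UT}
\begin{gathered}
\P[Z\geq\lambda m_S]\le e^{-c\lambda},\qquad \P[Z<m_S/\lambda]\le C/\lambda,\\
\P[w_x\geq\lambda m_S]\le Ce^{-c\lambda}\P[w_x\geq m_S].
\end{gathered}
\end{equation}
Consequently $m_S\asymp\E Z\asymp\|Z\|_2\le\sqrt{\Sigma(S)}$.

\begin{lem}\label{conc}
Write $V=V_k(S)$ and $\Sigma=\Sigma(S)$.
\begin{itemize}
\item[(i)] $\|V\|_2\le C(k+\E V)$ and $\Sigma\le\sum_{x\in S}\E[|K_x|\wedge k]+\E V^2$.
\item[(ii)] $\E\sum_D|D\cap S|^2\exp(c|D\cap S|/\sqrt\Sigma)\le C\Sigma$, where the sum is over clusters.
\item[(iii)] For $u>0$, $\P[V\le\E V-u\sqrt\Sigma]\le e^{-u^2/2}$ and $\P[V\geq\E V+u\sqrt\Sigma]\le Ce^{-cu}$.
\end{itemize}
\end{lem}

\begin{proof}
Given $K_x$, the edges with no endpoint in $K_x$ keep their law. So on $A_x=\{|K_x|\geq k\}$ we have $V=w_x+V'$, where the conditional law of $V'$ is dominated by the law of $V$. Summing over $x\in S$ gives $\E V^2\le\E[VZ]+(\E V)^2$, and so $\|V\|_2\le\|Z\|_2+\E V$. As $Z\le k+V$, the first bound in (i) follows. For the second, distinguish whether the common cluster of $x$ and $y$ is smaller than $k$.

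By (\ref{UT}), for small $c$ the left side of (ii) is
\[
\sum_x\E\big[w_xe^{cw_x/\sqrt\Sigma}\big]\le C\sum_x\big(\E w_x+m_S\P[w_x\geq m_S]\big)\le C\Sigma.
\]

For (iii) we follow the proof of Janson's inequality \cite{J90}. The domination above shows that the derivative of $\log\E e^{tV}$ is at most $\sum_x\E[e^{tw_x};A_x]$ for $t\geq0$, and at least this sum for $t\le0$. In both cases integration gives
\[
\log\E e^{t(V-\E V)}\le\sum_x\E\Big[\frac{e^{tw_x}-1-tw_x}{w_x}\Big].
\]
The right side is at most $t^2\Sigma/2$ for $t\le0$. By (ii) it is at most $C$ for $t=c/\sqrt\Sigma$. Now apply Markov's inequality.
\end{proof}

\subsection{Truncated clusters}

A \emph{splitting} is a decomposition $\beta J(x-y)=J^0(x,y)+J^1(x,y)$ into nonnegative symmetric kernels. It may be random, with a translation invariant law. Given the splitting, we realize the configuration $\omega$ as the union of independent configurations $\omega^0$ and $\omega^1$ with these kernels. Note that $\omega$ is independent of the splitting. We call the clusters of $\omega^0$ \emph{cells}, write $Q_x$ for the cell of $x$, and set
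\[
Q=Q_0,\qquad j(x)=\sum_yJ^1(x,y),\qquad j(Q)=\sum_{x\in Q}j(x),\qquad \rho=\E j(0).
\]
We mainly use two splittings at an integer scale $R$. Both satisfy $\rho\le CR^{-\alpha}$.

In the \emph{long splitting}, $J^1(x,y)=\frac14\beta_c(R\vee\|x-y\|)^{-d-\alpha}$ for $x\neq y$.

In the \emph{box splitting}, we take a uniformly random translate of the tiling by boxes of side $R$, and $\omega^1$ consists of the edges between different boxes. Then $j(x)\le Cr^{-\alpha}$ if $x$ is at distance $r$ from the complement of its box. The bound on $\rho$ uses $\alpha<1$, as in \cite{BB24}.

We call the clusters of $\omega$ restricted to $\Z^d\setminus Q$ \emph{pieces}. Every cluster of $\omega$ other than $K$ is a piece. Let $\cG$ be generated by the splitting, by $\omega^0$, and by the edges of $\omega^1$ with no endpoint in $Q$. The \emph{rate} of a piece $D$ is $\lambda_D=\sum_{x\in Q,y\in D}J^1(x,y)$. Let $\sigma_D$ be the indicator that an edge of $\omega^1$ joins $D$ to $Q$. Then
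\begin{equation}\label{sum}
|K|=|Q|+\sum_D\sigma_D|D|,
\end{equation}
and given $\cG$ the $\sigma_D$ are independent, with means $1-e^{-\lambda_D}$. Given $Q$ and the splitting, $\omega$ is ordinary percolation on $\Z^d\setminus Q$. So for nondecreasing $g\geq0$,
\begin{equation}\label{dom}
\E\Big[\sum_D\lambda_Dg(|D|)\,\Big|\,Q,J^1\Big]\le j(Q)\,\E g(|K|).
\end{equation}
We also use the mass transport principle: $\E\sum_xg(0,x)=\E\sum_xg(x,0)$ for translation covariant $g$. For instance, it gives $\E[j(Q)g(|Q|)]=\E[j(0)|Q|g(|Q|)]$. These facts and the next lemma hold for any summable translation invariant kernel. Part (ii) is an integrated form of an inequality of Aizenman and Barsky \cite{AB87}.

\begin{lem}\label{loc}
For any splitting the following hold.
\begin{itemize}
\item[(i)] $\E[|K|\wedge t-|Q|\wedge t]\le\rho\mu(t)^2$ for $t>0$, including $t=\infty$ if $\chi<\infty$.
\item[(ii)] If $h>0$ and $M=\E[1-e^{-h|K|}]$, then $M\le\E[1-e^{-h|Q|-Mj(Q)}]$.
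\end{itemize}
\end{lem}

\begin{proof}
By (\ref{sum}) and (\ref{dom}), the left side of (i) is at most
\[
\mu(t)\E[j(Q);|Q|<t]=\mu(t)\E[j(0)|Q|;|Q|<t]\le\rho\mu(t)^2.
\]
By convexity, $\E[e^{-h\sigma_D|D|}\mid\cG]\geq\exp(-\lambda_D(1-e^{-h|D|}))$. Taking the product over $D$, and using Jensen's inequality and (\ref{dom}), we get (ii).
\end{proof}

Let $W_k$ be the number of vertices of $K$ whose cells have more than $k$ vertices.

\begin{lem}\label{expl}
\begin{itemize}
\item[(i)] Let $h,u>0$ and $T(Q)=h|Q|+uj(Q)$. If $\E e^{T(Q)}\le1+u$, then $\E[e^{h|K|}-1;|K|<\infty]\le u$.
\item[(ii)] For a long splitting with $\rho\mu(k)\le1/4$,
\[
\E\big[e^{|K|/2k}-1;\ |K|<\infty,\ W_k=0\big]\le2\mu(k)/k.
\]
\end{itemize}
\end{lem}

\begin{proof}
We explore $K$, keeping an explored set $U$ and a list of vertices. Initially $U$ is empty and the list consists of the origin. At each step we remove a vertex $y$ from the list. If $y\notin U$, we take a fresh copy of the splitting, reveal the cell $Q'$ of $y$ in $\Z^d\setminus U$, and add it to $U$. We then append to the list the unexplored endpoints of the edges of $\omega^1$ that leave $Q'$.

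Let $Y=e^{h|U|}(1+u)^N$, where $N$ is the length of the list. Removing $y$ divides $Y$ by $1+u$. Given $Q'$ and the splitting, the rest of the step multiplies $Y$ by a factor of mean at most $e^{T(Q')}$. Given the past, $T(Q')$ is dominated by $T(Q)$. So $Y$ is a supermartingale with $Y\geq1$ and initial value $1+u$. It ends at $e^{h|K|}$ when $K$ is finite, and (i) follows.

For (ii), take $h=1/2k$ and $u=2\mu(k)/k$, so that $T(Q')\le|Q'|/k$. If a cell with more than $k$ vertices is found, stop without adding it to $U$. The mean of the factor is now at most $\E e^{(|K|\wedge k)/k}\le1+u$, and we conclude as before.
\end{proof}

\subsection{Random graphs of finite rank}

We need a consequence of Theorem 3.1(i) of Bollob\'as, Janson and Riordan \cite{BJR07}. Suppose that $n$ vertices have types whose empirical law converges to $\nu$, and that types $w,w'$ are joined with probability $1-e^{-\kappa(w,w')/n}$, where $\kappa\geq0$ is bounded, continuous and symmetric. If the integral operator with kernel $\kappa$ has norm greater than $1$ on $L^2(\nu)$, then the largest component has size of order $n$ with probability tending to one.

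\begin{lem}\label{rank}
Given $N$, $C_0$ and $\eta>0$, there are $c>0$ and $n_0$ with the following property. Let $n\geq n_0$, and let $w_1,\dots,w_n\in[0,C_0]^N$ satisfy $\sum_i\|w_i\|_1^2\geq(1+\eta)Nn$. Join $i$ and $i'$ independently with probability $1-e^{-\langle w_i,w_{i'}\rangle/n}$. Then the largest component has mean size at least $cn$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of examples with $n\to\infty$ in which the mean size is $o(n)$. Along a subsequence the empirical law of the $w_i$ converges to some $\nu$. The norm of the operator with kernel $\langle w,w'\rangle$ is the top eigenvalue of $\int ww^{\mathsf T}d\nu$. This is at least $N^{-1}\int\|w\|_1^2\,d\nu\geq1+\eta$, which contradicts the quoted theorem.
\end{proof}

\section{The tail of the cluster size}\label{s:tail}

This section proves the following theorem, which for $\beta=\beta_c$ is (\ref{crit}).

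\begin{theo}\label{tail}
For all $\beta$ near $\beta_c$ and all $t\geq1$,
\[
c\,t^{-b}e^{-C\Phi(t)}\le G(t)\le C\,t^{-b}e^{-c\Phi(t)}.
\]
\end{theo}

\subsection{The subcritical case}

We start with an exponential moment.

\begin{lem}\label{subexp}
If $\beta<\beta_c$, then $\E[e^{c|K|/\zeta}-1]\le C\zeta^{-b}$.
\end{lem}

\begin{proof}
For $d>3\alpha$ we have $\zeta=\chi^2$, and the claim follows by summing (\ref{tree}). Let $d<3\alpha$. Take a box splitting with $R^\alpha\asymp\chi$ and $\rho\chi\le1/4$. Then $R^f\asymp\zeta$ and $R^d\asymp\zeta^{1+b}$. We check the hypothesis of Lemma \ref{expl}(i) for $u=\eta\zeta^{-b}$ and $h=u/4\chi=\eta/4\zeta$, with $\eta$ small. Write $T=T(Q)$. Since $\E T\le h\chi+u\rho\chi\le u/2$ and $e^T\le1+T+T^2e^T$, it suffices to show that $\E[T^2e^T]\le u/2$.

Let $S_i$ be the set of points of $B_R$ whose $\ell^\infty$ distance to the complement lies in $[2^i,2^{i+1})$, and keep only the nonempty sets. Each $S_i$ lies in $2d$ slabs of width $2^{i+1}$. So (\ref{crit}) and $\alpha<1$ give $\Sigma(S_i)\le C|S_i|2^{i\alpha}\le CR^{d-1}2^{i(1+\alpha)}$, and
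\[
\sum_i2^{-i\alpha}\sqrt{\Sigma(S_i)}\le CR^{(d-\alpha)/2}\le C\zeta^b.
\]
Let $\gamma_i$ be the terms of this sum, normalized to add up to $1$. For a cell $Q'\subset B_R$ put $X(Q')=\sum_i\gamma_i|Q'\cap S_i|/\sqrt{\Sigma(S_i)}$. On $S_i$ we have $h+uj(x)\le Cu2^{-i\alpha}$. Hence $T(Q')\le C\eta X(Q')$ and $|Q'|\le T(Q')/h\le C\zeta X(Q')$. The function $x^3e^{cx}$ is convex and superadditive, and cells are subsets of clusters. So Lemma \ref{conc}(ii) gives $\E\sum_{Q'}X(Q')^3e^{cX(Q')}\le C$ for small $c$. For small $\eta$ we conclude that
\[
\E[T^2e^T]=R^{-d}\,\E\sum_{Q'}|Q'|T(Q')^2e^{T(Q')}\le C\eta^2\zeta R^{-d}\le C\eta u\le u/2.\qedhere
\]
\end{proof}

The next bound holds on both sides of $\beta_c$. Its proof is a change of measure, a method that goes back to Newman \cite{N86}.

\begin{lem}\label{tilt}
If $d>3\alpha$, then $G(t)\geq ct^{-1/2}e^{-Ct/\zeta}$ for $t\geq1$.
\end{lem}

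\begin{proof}
Fix $L$ such that $A=\{t\le|K|\le Lt\}$ has $\P_c[A]\geq ct^{-1/2}$. Give each pair a Poisson number of parallel edges with mean $\beta J$. Explore $K$ one vertex at a time, examining all new pairs that contain the vertex, for at most $Lt$ steps. This determines whether $A$ occurs. Let $H\le Ct$ be the sum of $J$ over the examined pairs, and $N$ the number of edges found. With $\varepsilon=|\beta-\beta_c|$, the logarithm of the likelihood ratio of $\P$ to $\P_c$ is
\[
N\log(\beta/\beta_c)-(\beta-\beta_c)H\geq-C\varepsilon|N-\beta_cH|-C\varepsilon^2t.
\]
Moreover $\E_c(N-\beta_cH)^2=\beta_c\E_cH\le C\mu_c(Lt)\le Ct\P_c[A]$. Jensen's inequality under $\P_c[\,\cdot\mid A]$ gives $\P[A]\geq\P_c[A]\exp(-C\varepsilon\sqrt t-C\varepsilon^2t)$. Now use (\ref{mf}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tail} for $\beta<\beta_c$]
The upper bound follows from $F\le F_c$ for $t\le\zeta$, and from Lemma \ref{subexp} for $t\geq\zeta$. By Lemma \ref{tilt}, only the lower bound for $d<3\alpha$ remains.

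Use the splitting of Lemma \ref{subexp}. By Lemma \ref{loc}(i), $\E|Q|\geq3\chi/4$. For a small constant $\kappa$ we have $\mu(\kappa\zeta)\le\mu_c(\kappa\zeta)\le\chi/4$. Also $\E|K|^2\le C\zeta^{2-b}$ by Lemma \ref{subexp}. The Cauchy--Schwarz inequality gives $\P[|Q|\geq\kappa\zeta]\geq c\zeta^{-b}$. So the number of vertices of a box that lie in cells of size at least $\kappa\zeta$ has mean at least $c\zeta$. By Lemma \ref{conc}(i) and the second moment method, $\P[Z_R\geq\kappa\zeta]\geq c$.

Two such cells in adjacent boxes are joined with probability at least $c$, because $\zeta^2R^{-2f}\asymp1$. Using a row of $\lceil t/\kappa\zeta\rceil$ boxes and independence, we get $F(t)\geq c\zeta^{-b}e^{-Ct/\zeta}$. This is the claim for $t\geq\zeta$. For $t<\zeta$, apply this bound at a parameter $\beta'\in[\beta_c/2,\beta]$ with $\zeta(\beta')=t\vee\zeta(\beta_c/2)$, and use monotonicity.
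\end{proof}

\subsection{The giant cluster in a box}

We first record a finite-size criterion of the kind used in \cite{B02,H22b}.

\begin{lem}\label{double}
There is a constant $A_0$ such that if $\E Z_R\geq A_0R^f$, then $\E Z_{2^iR}\geq2^{id-1}\E Z_R$ for all $i\geq0$, and $\theta\geq\frac12R^{-d}\E Z_R$.
\end{lem}

\begin{proof}
Choose a largest cluster in each of the $2^d$ boxes of side $R$ in $B_{2R}$. A chosen cluster of size $z$ fails to be joined to the largest of them with probability at most $\exp(-cz^2R^{-2f})$. Since $z\exp(-cz^2R^{-2f})\le CR^f$, we get $\E Z_{2R}\geq2^d\E Z_R-CR^f$. As $f<d$, iteration gives the first claim. The second follows from $F(t)\geq r^{-d}(\E Z_r-t)$, on letting $r=2^iR\to\infty$ and then $t\to\infty$.
\end{proof}

Let $Z_R^0$ be defined as $Z_R$, but for the configuration $\omega^0$ of the long splitting at scale $R$. For $d<3\alpha$, the proof of the next lemma uses that mean-field behaviour is incompatible with $b<1/2$. This observation is also central to \cite{H25b}.

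\begin{lem}\label{key}
There is a constant $A_1$ such that the following holds for $\beta>\beta_c$ near $\beta_c$. Let $k$ be the least positive integer with $F(k)\geq A_1k^{-b}$. Then there is an integer $R$ with
\[
R^\alpha\asymp k^{1-b},\qquad \E Z^0_R\geq\max\{A_0R^f,\ ck^{-b}R^d\}.
\]
\end{lem}

\begin{proof}
The integer $k$ exists because $\theta>0$, and $k\geq A_1^{1/b}$. Until $A_1$ is fixed, constants do not depend on it. Minimality gives $F(t)\le2A_1t^{-b}$ for $0<t\le k$. So $M=\E[1-e^{-|K|/k}]$ satisfies
\begin{equation}\label{reg}
\tfrac12A_1k^{1-b}\le kM\le\mu(k)\le4A_1k^{1-b},\qquad \mu(t)\le8kM(t/k)^{1-b}\quad(t\le k).
\end{equation}

\emph{Step 1: a splitting.} Let $\ell\geq8$ be a constant chosen below, and put $a=(\ell-1)/(kM)$. Choose an integer $r\asymp a^{-1/\alpha}$ such that $q=ar^{-d}$ is at most $\beta_cJ/2$ on all pairs in a box of side $r$. This is possible when $A_1$ is large. Let $R=\ell'r$, and divide each box of a random tiling at scale $R$ into $N=(\ell')^d$ sub-boxes of side $r$. On pairs in different boxes let $J^1=\beta J$. On pairs in the same box let $J^1$ be the kernel of the long splitting at scale $R$, plus $q$ if the pair lies in one sub-box.

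Let $j'$ be the part of $j$ that does not come from $q$. Then $j\le a+j'$ and $\E j'(0)\le CR^{-\alpha}$. By (\ref{reg}) we can choose the integer $\ell'$, depending only on $\ell$, so that $\mu(k)\E j'(0)\le1/\ell$. In particular $\rho\le2a$.

Put $u=1/k+aM=\ell/k$. Lemma \ref{loc}(ii), mass transport and $xe^{-ux}\le x\wedge k$ give
\[
M\le\E[1-e^{-u|Q|}]+M\E[j'(Q)e^{-u|Q|}]\le\E[1-e^{-u|Q|}]+M/\ell.
\]
With $g(x)=(1-e^{-ux})/u\le x\wedge k$, this yields
\begin{equation}\label{almost}
a\,\E g(|Q|)\geq(1-1/\ell)^2\geq1-2/\ell.
\end{equation}

\emph{Step 2: a supercritical margin.} We claim that for some $k_2\asymp k$,
\begin{equation}\label{margin}
a\,\E[|Q|\wedge k_2]\geq1+3/\ell.
\end{equation}

Let $d<3\alpha$. Take $k_2=k$ and $k_0=k(32\ell)^{-1/(1-b)}$. Then $a\mu(k_0)\le1/4$, so $a\E[g(|Q|);|Q|\geq k_0]\geq1/2$. The inequality $y/(1-e^{-y})\geq1+y/2$ shows that $x\wedge k\geq(1+uk_0/2)g(x)$ for $x\geq k_0$. Hence
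\[
a\,\E[|Q|\wedge k]\geq1-2/\ell+uk_0/4\geq1-2/\ell+c\,\ell^{-b/(1-b)}.
\]
As $b<1/2$, we get (\ref{margin}) by fixing $\ell$ large.

Let $d>3\alpha$. Take $\ell=80$ and define $k_2$ by $a\mu_c(k_2)=1/4$. Make the splitting of Step 1 at $\beta_c$, with the same $r$, $R$ and $q$. Its cells are dominated by those at $\beta$, and it also has $\rho\le2a$. Lemma \ref{loc}(i) gives $a\E_c[|Q|\wedge k_2]\geq1/8$. Now fix $A_1>2\sup_tt^bF_c(t)$ so large that $a\mu_c(k)\le C/A_1\le1/16$. Then $k<k_2\le Ck$. Since $x\wedge k_2-x\wedge k$ is nondecreasing,
\[
a\,\E[|Q|\wedge k_2-|Q|\wedge k]\geq a\,\E_c[|Q|\wedge k_2-|Q|\wedge k]\geq1/16=5/\ell.
\]
Together with (\ref{almost}) this proves (\ref{margin}).

In both cases $q\asymp R^{-2f}$, and we may assume that $R^f/k$ is as large as we wish. Indeed, for $d<3\alpha$ we have $R^f/k\asymp A_1^{f/\alpha}$, and $A_1$ is still free. For $d>3\alpha$ we use (\ref{dim}), noting that $k\to\infty$ as $\beta\downarrow\beta_c$ by the continuity of $F$ in $\beta$.

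\emph{Step 3: the giant cluster.} Work in one box of side $R$. Divide each cell $Q'$ into subsets, called chunks, with sizes between $|Q'|\wedge k_2$ and $3k_2$. Discard the chunks smaller than $k_1=k(8\ell^2)^{-1/(1-b)}$. Let $Y$ be $aR^{-d}=q/N$ times the sum of the squared sizes of the remaining chunks. Since $a\mu(k_1)\le1/\ell$, (\ref{margin}) gives $\E Y\geq1+2/\ell$. By Lemma \ref{conc}(i),
\[
\|Y\|_2\le Ck_2aR^{-d}\big(k_1+R^d\mu(k_1)/k_1\big)\le C.
\]
Therefore $\P[Y\geq1+1/\ell]\geq c$.

On this event, keep a minimal family of chunks that contributes at least $1+1/\ell$ to $Y$. It has $n'\asymp R^{2f}/k^2$ members. To each member assign the vector of the sizes of its intersections with the $N$ sub-boxes, multiplied by $\sqrt{qn'}$. These vectors are bounded by a constant, and they satisfy the hypothesis of Lemma \ref{rank} with $\eta=1/\ell$. The edges of rate $q$ are independent of the cells, and they join the chunks with exactly the probabilities in that lemma. Hence $\E Z_R^0\geq cR^{2f}/k$. This exceeds $A_0R^f$ when $R^f/k$ is large. Once $A_1$ is fixed, $R^\alpha\asymp k^{1-b}$ and $R^{2f}/k\asymp k^{-b}R^d$.
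\end{proof}

By Lemmas \ref{double} and \ref{key}, $ck^{-b}\le\theta\le F(k)\le Ck^{-b}$. So for $\beta>\beta_c$ near $\beta_c$,
\begin{equation}\label{stab}
k\asymp\zeta,\qquad F(t)\le C(t\wedge\zeta)^{-b}\quad(t>0).
\end{equation}

\begin{prop}\label{giant}
There is a constant $c_0>0$ with the following property. For $\beta>\beta_c$ near $\beta_c$ there is an integer $\xi$ with $\xi^\alpha\asymp\zeta^{1-b}$ such that for all $R\geq\xi$,
\[
\E Z_R\geq c_0\theta R^d,\qquad \P[Z_R<c_0\theta R^d]\le C\exp(-c\theta^2R^{d-\alpha}).
\]
\end{prop}

\begin{proof}
Let $R_0$ be the scale given by Lemma \ref{key}. For $d<3\alpha$ take $\xi=R_0$, so that $\theta^2\xi^{d-\alpha}\asymp1$. For $d>3\alpha$ we first find $\xi\asymp R_0$ such that
\begin{equation}\label{base}
\P[Z_\xi<c\theta\xi^d]\le2\exp(-c\theta^2\xi^{d-\alpha}).
\end{equation}
In this case $\theta\asymp R_0^{-\alpha}$, $k\asymp R_0^{2\alpha}$, and $\theta^2R_0^{d-\alpha}\to\infty$ as $\beta\downarrow\beta_c$.

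The kernel $J^0$ of the long splitting at scale $R_0$ has mean cluster size at least $R_0^{-d}\E(Z^0_{R_0})^2\geq c\theta^2R_0^d$. Let $A$ be a large constant. For $\beta$ near $\beta_c$ we can multiply $J^0$ by a factor less than $1$ so that its mean cluster size becomes $\chi'=AR_0^\alpha$. Apply to this kernel the box splitting at a multiple $\xi$ of $R_0$, and let $Q'$ be the cell of the origin. By Lemma \ref{loc}(i), $\E|Q'|\geq3\chi'/4$ if $\xi/R_0$ is a large constant depending on $A$. For large $A$ we have $\mu(k)\le\chi'/4$, while $\E|Q'|^2\le(\chi')^3$ by (\ref{tree}). So the integral of $\P[|Q'|\geq t]$ over $[k,4(\chi')^2]$ is at least $\chi'/4$. Some $t$ in this interval therefore satisfies
\[
t\,\P[|Q'|\geq t]\geq cAR_0^\alpha/\log A.
\]

Let $V$ be the number of vertices of $B_\xi$ in cells of size at least $t$. Divide $B_\xi$ into $N$ sub-boxes of side $R_0$. Inside each of them we can still add independent edges of rate $q=cR_0^{-2f}$, which come from the long splitting. Fix $A$ so large that $qt\E V\geq32N$. Then $\E V\geq c\theta\xi^d$. Lemma \ref{conc}(iii), with $\Sigma\le\xi^d\chi'$, gives $\P[V<\E V/2]\le\exp(-c\theta^2\xi^{d-\alpha})$.

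Condition on cells with $V\geq\E V/2$, and add the edges of rate $q$. Suppose that every resulting cluster has size at most $V/2N$. Then at least $V^2/4N$ pairs of the $V$ vertices lie in the same sub-box and in different clusters. Some two-colouring of the clusters separates at least half of these pairs, and no separated pair carries an edge. The colouring is constant on each of the at most $V/t$ cells. So this event has probability at most
\[
2^{V/t}\exp(-qV^2/8N)\le\exp(-qV^2/16N)\le\exp(-c\theta^2\xi^{d-\alpha}).
\]
This proves (\ref{base}).

In both cases Lemma \ref{double} applies at scale $\xi$. Since $\E Z_R$ is increasing in $R$, it gives the first claim. By (\ref{UT}), a box of side $r=2^i\xi$ contains a cluster of size at least $c\theta r^d$ with probability at least $15/16$. Call such a box good.

Put $H=\theta^2R^{d-\alpha}$ and let $A_2$ be a large constant. We may assume that $H\geq2^dA_2$. Take the least $i\geq0$ such that $r=2^i\xi$ satisfies $(R/r)^d\le H/A_2$. Then $r\le R$, and $B_R$ contains $N'=\lfloor R/r\rfloor^d$ disjoint boxes of side $r$. Fewer than half of them are good with probability at most $2^{-N'}$. If $i\geq1$ or $d<3\alpha$, then $N'\geq cH/A_2$. If $i=0$ and $d>3\alpha$, then (\ref{base}) improves the bound to $\exp(-cN'\theta^2\xi^{d-\alpha})\le e^{-cH}$.

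Suppose that at least half of the boxes are good, and choose a largest cluster in each good box. If no cluster of $B_R$ contains a third of the chosen clusters, they can be divided into two groups, each containing at least a third of them, with no edge between the groups. This has probability at most $2^{N'}\exp(-c(\theta R^d)^2R^{-2f})=2^{N'}e^{-cH}$, where $c$ does not depend on $A_2$. As $N'\le H/A_2$, taking $A_2$ large completes the proof.
\end{proof}

\subsection{The supercritical case}

\begin{proof}[Proof of Theorem \ref{tail} for $\beta>\beta_c$]
Let $t\geq\zeta$. Use the box splitting at the least scale $R\geq\xi$ with $c_0\theta R^d\geq2t$. Since $\theta\xi^{-\alpha}\asymp1/\zeta$,
\[
\Phi(t)\asymp t\theta R^{-\alpha}\le C\theta^2R^{d-\alpha}.
\]
Call a cell huge if it has at least $c_0\theta R^d$ vertices. Call a vertex poor if the next box after its own, in the first coordinate direction, contains no huge cell. By mass transport, Harris' inequality and Proposition \ref{giant},
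\[
\P[t\le|K|<2t,\ \text{at least half of $K$ is poor}]\le2\P[|K|\geq t,\ 0\text{ is poor}]\le CF(t)e^{-c\Phi(t)}.
\]
Let $K'\subset K$ be the cluster of the origin after all huge cells are deleted. If $|K|<2t$, then $K=K'$ and no edge joins $K'$ to a huge cell. Given the tiling, $\omega^0$ and $K'$, the edges of $\omega^1$ between $K'$ and the huge cells keep their law. If $K'$ has at least $t/2$ vertices that are not poor, these edges have total rate at least $ct\theta R^{-\alpha}$. Altogether, by (\ref{stab}),
\[
\P[t\le|K|<2t]\le C\zeta^{-b}e^{-c\Phi(t)}.
\]
Summing over $t,2t,4t,\dots$ and using (\ref{Phi}) gives the upper bound for $t\geq\zeta$. For $t\le\zeta$ it follows from (\ref{stab}).

For the lower bound keep the same splitting. We have $\P[|Q|\geq t]\geq R^{-d}(\E Z_R-t)\geq c\theta$. By Lemma \ref{conc}(i) with $k=\zeta$, and by (\ref{stab}),
\[
\E\big|K\cap[-R,R]^d\big|\le R^{-d}\,\Sigma(B_{3R})\le C\theta^2R^d.
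\]
Let $\Lambda$ be the total rate of the infinite pieces. By (\ref{dom}), $\E\Lambda\le\theta\E[j(0)|Q|]\le C\theta^3R^{d-\alpha}$. Since $\P[|K|<\infty\mid\cG]=e^{-\Lambda}$, Jensen's inequality gives
\[
G(t)\geq\E[e^{-\Lambda};|Q|\geq t]\geq c\theta\exp(-C\theta^2R^{d-\alpha}).
\]
This is the required bound whenever $t\asymp\theta R^d$.

For $d>3\alpha$ this covers $t\geq\zeta\vee\theta\xi^d$. For smaller $t$ we have $\Phi(t)\asymp t/\zeta$, and Lemma \ref{tilt} applies. For $d<3\alpha$ it covers all $t\geq\zeta$, because $\theta\xi^d\asymp\zeta$. If $t\le\kappa\zeta$ with $\kappa$ small, then $G(t)\geq F_c(t)-\theta\geq ct^{-b}$. If $\kappa\zeta\le t\le\zeta$, use $G(t)\geq G(\zeta)$.
\end{proof}

\section{Local estimates}\label{s:local}

We now turn to our main result.

\begin{theo}\label{main}
Let $d\geq1$, $0<\alpha<1$ and $d\neq3\alpha$. There are positive constants $\varepsilon_0,c,C$ such that for $|\beta-\beta_c|\le\varepsilon_0$ and all $n\geq1$,
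\[
c\,n^{-1-1/\delta}e^{-C\Phi(n)}\le\P[|K|=n]\le C\,n^{-1-1/\delta}e^{-c\Phi(n)}.
\]
\end{theo}

The theorem is trivial for bounded $n$. So we fix $n$ and assume that $s=n\wedge\zeta$ is large. By Theorem \ref{tail}, $F(t)\asymp t^{-b}$ and $\mu(t)\asymp t^{1-b}$ for $1\le t\le s$. Unless stated otherwise, we use a long splitting at a scale $R$ with $R^\alpha\asymp s^{1-b}$. By (\ref{dim}) we can choose $R$ so that
\begin{equation}\label{choice}
\rho\mu(s)\le1/4,\qquad \lambda_D\le|Q||D|/s^2\quad\text{for every piece }D.
\end{equation}
Put $v=R^ds^{-b}$. Then $sv\asymp R^{2f}$ and $v\geq cs$.

\subsection{Clusters of a given scale}

Let $L\geq4$ be an integer. We call $1,L,L^2,\dots$ \emph{scales}, and say that a set has scale $m$ if its size lies in $(m/L,m]$. By Theorem \ref{tail} and (\ref{Phi}), we can fix $L$ so large that $G(m/2)\le G(2m/L)/2$ for all scales $m>1$. Then
\begin{equation}\label{window}
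\P[2m/L\le|K|\le m/2]\geq cm^{-b}e^{-C\Phi(m)}.
\end{equation}
Let $N_m(S)$ be the number of vertices of $S$ whose clusters have scale $m$. Let $\Lambda_m=\sum\lambda_D$ and $X_m=\sum\sigma_D|D|$, where the sums are over the pieces of scale $m$.

\begin{lem}\label{transfer}
Let $E_x$, $x\in\Z^d$, be the translates of an event $E_0$ depending on $\omega$. For $1\le k\le s$,
\[
\P\big[k<|Q|<\infty,\ E_x\text{ holds for at least half of the }x\in Q\big]\le Ck^{-b}\,\P\Big[\bigcup_{x\in B_R}E_x\Big]^{1/2}.
\]
\end{lem}

\begin{proof}
By mass transport and translation invariance, the left side is at most
\[
2\P[|K|\geq k,E_0]\le2R^{-d}\,\E\Big[V_k(B_R);\bigcup_{x\in B_R}E_x\Big].
\]
Since $k\le Cv$, Lemma \ref{conc}(i) gives $\|V_k(B_R)\|_2\le CR^dk^{-b}$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{small}
There is a constant $c_1>0$ such that for every scale $m$ and $m\le k\le s$,
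\[
\P\big[k<|Q|<\infty,\ \Lambda_m<c_1(k/s)(s/m)^b\big]\le Ck^{-b}\exp(-c(s/m)^b).
\]
\end{lem}

\begin{proof}
By (\ref{window}), and by $p(1)\geq c$ when $m=1$, we have $\E N_m(B_R)\geq2c'v(s/m)^b$ for a constant $c'>0$. Lemma \ref{conc}(i), applied at size $s$, gives $\Sigma(B_R)\le Cv^2$. The variable $N_m(B_R)$ is a difference of two variables of the form $V_t(B_R)$. So Lemma \ref{conc}(iii) gives
\[
\P[N_m(B_R)<c'v(s/m)^b]\le C\exp(-c(s/m)^b).
\]
This event contains $E_x=\{N_m(x+[-R,R]^d)<c'v(s/m)^b\}$ for all $x\in B_R$. If $|Q|>k$, every cluster of scale $m$ is a piece. If moreover $E_x$ fails for half of the $x\in Q$, then $\Lambda_m\geq ckR^{-2f}v(s/m)^b\geq c_1(k/s)(s/m)^b$. Now use Lemma \ref{transfer}.
\end{proof}

Clusters much larger than $s$ are rare, but many of them can be found far away.

\begin{lem}\label{large}
Fix $\kappa_0>0$. There is a constant $C_1$ such that for every scale $m>1$ in $[\kappa_0s,n]$ and every integer $\Gamma\geq e^{C_1(1+\Phi(m))}$,
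\[
\P[N_m(B_{\Gamma^2R})<\Gamma m+v]\le\Gamma^{-\alpha/4}.
\]
\end{lem}

\begin{proof}
Write $e_m$ for any quantity of the form $e^{C(1+\Phi(m))}$. By (\ref{Phi}), $m/s\le e_m$. Also $F(m/L)\le Cs^{-b}$ and $\mu(m)\le Cms^{-b}$. Let $g$ be an $(L/m)$-Lipschitz function with values in $[0,1]$, equal to $1$ on $[2m/L,m/2]$ and to $0$ outside $(m/L,m)$. By (\ref{window}), $\bar g=\E g(|K|)\geq s^{-b}/e_m$.

In this proof only, take the box splitting at scale $r=\Gamma R$. Lemma \ref{loc}(i) gives
\[
\E\big|g(|K|)-g(|Q|)\big|\le Cm^{-1}r^{-\alpha}\mu(m)^2\le e_m\Gamma^{-\alpha}\bar g.
\]
Divide $B=B_{\Gamma^2R}$ into $\Gamma^d$ boxes of side $r$. For the cells of this fixed tiling, the last bound holds on average over $x\in B$. The sums of $g(|Q_x|)$ over the different boxes are independent. By Lemma \ref{conc}(i), each has $L^2$ norm at most $C(m+r^ds^{-b})\le e_mr^d\bar g$. Therefore
\[
\E\Big|\sum_{x\in B}g(|K_x|)-\bar g|B|\Big|\le e_m(\Gamma^{-\alpha}+\Gamma^{-d/2})\,\bar g|B|.
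\]
For large $C_1$ we have $\bar g|B|/2\geq\Gamma^2v/e_m\geq\Gamma m+v$. The claim follows from Markov's inequality.
\end{proof}

Finally, suppose that $\lambda_D\le1$ for all pieces of scale $m$. The identity $|1-a+ae^{iy}|^2=1-2a(1-a)(1-\cos y)$ then gives
\begin{equation}\label{cf}
\big|\E[e^{iuX_m}\mid\cG]\big|\le\exp\big(-c(mu)^2\Lambda_m\big)\qquad\text{for }m|u|\le3\pi/2.
\end{equation}

\subsection{The upper bound}

\begin{prop}\label{lip}
For $n\le l<2n$, we have $|p(l+1)-p(l)|\le C(n/s)^2s^{-2-b}$.
\end{prop}

\begin{proof}
Fix a smooth function $\varphi$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. Put $\phi(u)=\E[\varphi(|K|/n)e^{iu|K|}]$, where infinite clusters contribute zero. By Fourier inversion,
\[
|p(l+1)-p(l)|\le\int_{-\pi}^\pi|u\phi(u)|\,du.
\]
Always $|\phi(u)|\le CF(n/2)\le Cs^{-b}$. So it suffices to show that, with $T=s|u|$,
\begin{equation}\label{decay}
|\phi(u)|\le C(n/s)s^{-b}T^{-3}\qquad\text{if }|u|\le\pi\text{ and }T\geq3\pi n/s.
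\end{equation}

Let $m$ be the largest scale not exceeding $\pi/|u|$, and let $k=s(m/s)^{b/2}$. Then $s/m\asymp T$, $m\le s^2/3n$ and $m\le k\le s$. By Lemma \ref{expl}(ii), the event $W_k=0$ contributes at most $Ck^{-b}e^{-s/4k}$ to $|\phi(u)|$. By mass transport, the contribution of $W_k>0$ equals
\[
\E\Big[\frac n{W_k}\,\psi(|K|/n)e^{iu|K|};\ k<|Q|\le3n\Big],\qquad \psi(x)=x\varphi(x).
\]
Here $n/W_k\le n/k$. By Lemma \ref{small}, the part where $\Lambda_m<c_1(s/m)^{b/2}$ has modulus at most $C(n/k)k^{-b}e^{-cT^b}$.

On the remaining event, condition on $\cG$ and on all $\sigma_D$ for which $D$ does not have scale $m$. This determines $|K|-X_m$. It also determines $W_k$, since pieces are unions of cells and $m\le k$. By (\ref{choice}), every piece of scale $m$ has $\lambda_D\le1$. Write $\psi(x)=\int\tilde\psi(y)e^{ixy}dy$, where $\tilde\psi$ is rapidly decreasing. The conditional expectation of $\psi(|K|/n)e^{iu|K|}$ has modulus at most
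\[
\int|\tilde\psi(y)|\,\big|\E[e^{i(u+y/n)X_m}\mid\cG]\big|\,dy\le C\exp(-cT^{b/2})+CT^{-4}.
\]
Here we used (\ref{cf}) for $|y|\le n|u|/2$, where $\pi/2L\le m|u+y/n|\le3\pi/2$, and the decay of $\tilde\psi$ elsewhere. Since $\P[|Q|>k]\le Ck^{-b}$ and $(n/k)k^{-b}\le C(n/s)s^{-b}T$, the three contributions give (\ref{decay}).
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
For an integer $1\le h\le n$, compare $p(n)$ with the average of $p(n),\dots,p(n+h-1)$. Theorem \ref{tail} and Proposition \ref{lip} give
\[
p(n)\le Ch^{-1}s^{-b}e^{-c\Phi(n)}+C(h-1)(n/s)^2s^{-2-b}.
\]
Take $h=\lceil se^{-c\Phi(n)/2}\rceil$, and absorb the powers of $n/s$ by (\ref{Phi}).
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
We construct an event in $\cG$ of probability at least $cs^{-b}$, on which $\P[|K|=n\mid\cG]\geq cs^{-1}e^{-C\Phi(n)}$. This suffices, as $s\le n$.

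\emph{Step 1: the cell of the origin.} Let $k=\kappa s$ with $\kappa$ small. By Lemma \ref{loc}(i),
\[
\P[k<|Q|\le s/4]\geq F(2k)-\rho\mu(2k)^2/k-F(s/4)\geq(c-C\kappa^{1-b}-C\kappa^b)k^{-b}.
\]
Fix $\kappa$ so that the last bracket is positive. By (\ref{dom}) and (\ref{choice}), $\Xi=\sum_D\lambda_D(|D|\wedge s)$ satisfies $\E[\Xi\mid Q]\le|Q|/4$. Let $m_1$ be the largest scale not exceeding $\kappa_1s$, where $\kappa_1\le\kappa$. For small $\kappa_1$, Markov's inequality and Lemma \ref{small} show that with probability at least $cs^{-b}$,
\begin{equation}\label{good}
\kappa s<|Q|\le s/4,\qquad \Xi\le s/8,\qquad \Lambda_m\geq c_1\kappa(s/m)^b\ \text{ for all scales }m\le m_1.
\end{equation}
We fix $\kappa_1$ and work on this event.

\emph{Step 2: small pieces.} Let $m_0$ be a scale with $1<m_0\le m_1$. Call a piece fine if its scale is at most $m_1$ and differs from $m_0$. Call all other pieces coarse, including the infinite ones. Let $X'$ and $X''$ be the sums of $\sigma_D|D|$ over the fine and the coarse pieces, and put $\nu(l)=\P[X'=l\mid\cG]$.

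For $\pi/m_1\le|u|\le\pi$, apply (\ref{cf}) to the largest scale $m\le\pi/|u|$ other than $m_0$. As $m|u|>\pi/L^2$, we get $|\E[e^{iuX'}\mid\cG]|\le\exp(-c(s|u|)^b)$. Fourier inversion gives $|\nu(l+1)-\nu(l)|\le C_2/s^2$, where $C_2$ does not depend on $m_0$. We now let $m_0$ be the largest scale not exceeding $m_1\wedge(s/2C_2)$, so that $m_0\asymp s$.

Since $\Xi\le s/8$, we have $\P[X'<s/4\mid\cG]\geq1/2$. So $\nu(l_0)\geq1/s$ for some integer $l_0\in[0,s/4)$. Hence
\begin{equation}\label{flat}
\nu(l)\geq1/2s\qquad\text{for }l_0\le l\le l_0+m_0.
\end{equation}

\emph{Step 3: the supply of large pieces.} Let $N_0=L^2m_1/m_0$, which is bounded by a constant. For the scales $m\in[m_0,n]$ put $\Gamma_m=\lceil e^{C_1(1+\Phi(m))}\rceil$. Apply Lemma \ref{transfer} to the events
\[
E_x=\big\{N_m(x+[-\Gamma_m^2R,\Gamma_m^2R]^d)<\Gamma_mm+v\big\}.
\]
By Lemma \ref{large}, the exceptional probabilities add up to at most $Cs^{-b}\sum_m\Gamma_m^{-\alpha/8}$. By (\ref{Phi}), we can take $C_1$ so large that this is less than half the probability of (\ref{good}), and that $\Gamma_m\geq N_0+1$.

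Suppose that $E_x$ fails. After we discard $K$ and any $N_0$ pieces of scale $m$, at least $v$ vertices within distance $C\Gamma_m^2R$ of $x$ still lie in pieces of scale $m$. Recall that $sv\asymp R^{2f}$. So with probability at least $cs^{-b}$, (\ref{good}) holds together with the following $\cG$-measurable property. For each scale $m\in[m_0,n]$, after at most $N_0$ pieces of scale $m$ are removed, the remaining pieces of this scale have total rate at least $a_m=c\,\Gamma_m^{-4f}$. We may assume that $a_m\le1$.

\emph{Step 4: reaching the size $n$.} Start with the remainder $n-|Q|-l_0\in[0,n]$. Go through the scales in $(m_1,n]$ in decreasing order, and finish with $m_0$. At scale $m$, as long as the remainder is at least $m$, select a new piece of scale $m$ and subtract its size. Each scale $m>m_1$ starts with a remainder less than $Lm$, and the scale $m_0$ starts with one less than $Lm_1$. So at most $N_0$ pieces are selected at each scale. The final remainder lies in $[0,m_0)$.

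At every selection at scale $m$, the available pieces have total rate at least $a_m$. Hence the sum of $\prod\lambda_D$ over all possible sequences of selections is at least $\prod_ma_m^{N_0}$. A given set of pieces arises from at most $\prod_mN_0!$ sequences. The coarse pieces have total rate at most $L\Xi/m_0\le C$, and $1-e^{-\lambda}\geq\lambda e^{-\lambda}$. So a given set is exactly the set of coarse pieces with $\sigma_D=1$ with conditional probability at least $e^{-C}\prod\lambda_D$. Therefore
\[
\P\big[0\le n-|Q|-l_0-X''<m_0\mid\cG\big]\geq e^{-C}\prod_m\frac{a_m^{N_0}}{N_0!}\geq ce^{-C\Phi(n)},
\]
because $\sum_m(1+\Phi(m))\le C(1+\Phi(n))$ by (\ref{Phi}). Given $\cG$, the sums $X'$ and $X''$ are independent. So (\ref{sum}) and (\ref{flat}) give $\P[|K|=n\mid\cG]\geq cs^{-1}e^{-C\Phi(n)}$.
\end{proof}

We end with the moments of the finite cluster.

\begin{cor}
Fix an integer $j\geq1$. For $\beta\neq\beta_c$ near $\beta_c$,
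\[
\E\big[|K|^j;\ |K|<\infty\big]\asymp\zeta^{j-1/\delta}.
\]
For $\beta>\beta_c$ the right side equals $\theta^{1-j\delta}$. For $d>3\alpha$ it has order $|\beta-\beta_c|^{1-2j}$ on both sides of $\beta_c$, so the supercritical exponents take their mean-field values $\gamma'=1$ and $\Delta'=2$.
\end{cor}

\begin{proof}
Multiply the bounds of Theorem \ref{main} by $n^j$ and sum over $n$, using (\ref{Phi}). Then apply (\ref{mf}).
\end{proof}

\end{document}
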